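\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tS}{\widetilde{\mathcal{S}}}
\newcommand{\dR}{\mathrm{dR}}
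\newcommand{\cris}{\mathrm{cris}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}

\title{Periods of cubic fourfolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the image of the period map of smooth cubic fourfolds in every characteristic, including $2$ and $3$. It is the complement of two special divisors in an integral model of an orthogonal Shimura variety, as in the theorem of Laza and Looijenga over $\bC$. We use this to describe ordinary cubic fourfolds over a finite field in terms of lattices. We also decide which polynomials without cyclotomic factors arise from Frobenius on their primitive cohomology.
\end{abstract}

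\maketitle

\section{Introduction}
Let $X\subset\bP^5$ be a cubic fourfold; in this paper cubic fourfolds are always smooth. Over $\bC$, the lattice $\Lambda=H^4(X,\bZ)$ contains the square $h$ of the hyperplane class, and $L=h^\perp$ carries a Hodge structure of K3 type. Voisin \cite{Voi86} proved that this Hodge structure determines $X$. Confirming a conjecture of Hassett \cite{Has00}, Laza \cite{Laz10} and Looijenga \cite{Loo09} proved that a polarized Hodge structure of K3 type on $L$ comes from a cubic fourfold if and only if no root is a Hodge class. Here, a \emph{root} is a vector of norm $2$ in $L$ or a vector of norm $2/3$ in the dual lattice $L^\vee$. This paper extends their theorem to positive and mixed characteristic.

Fix a prime $p$, and let $\cM$ be the moduli stack of cubic fourfolds over $\bZ_{(p)}$. The quotient of the period domain has a natural model $\cN$ over $\bZ_{(p)}$, on which special endomorphisms of a Kuga--Satake abelian variety replace Hodge classes. The points at which a root appears form a closed subset $\cD\subset\cN$. See \S\ref{sec:space} for the definitions.

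For odd $p$, Madapusi Pera \cite[Theorem 5.14]{MP15} extended the period map over $\bZ_{(p)}$ and proved that it is \'etale, hence an open immersion after adding level structure. Yang \cite{Yan19} used it to prove a crystalline Torelli theorem for supersingular cubic fourfolds, and Ito \cite{Ito25} gave another construction over $\bQ$. For cubic surfaces, Achter \cite{Ach14} constructed an integral period map away from $6$ and studied its image. For cubic fourfolds, the image has not, to our knowledge, been determined in any positive characteristic.

\begin{theorem}\label{th:image}
For every prime $p$, the period map extends to an isomorphism of stacks over $\bZ_{(p)}$
\[ \pi\colon\cM\xrightarrow{\ \sim\ }\cN\setminus\cD. \]
\end{theorem}

The proof of surjectivity does not analyze degenerations. The moduli space of cubic fourfolds is affine, so the complement of the image has pure codimension one. The special fiber of $\cN$ is irreducible, so this complement is determined by its generic fiber. A first consequence is a criterion for good reduction.

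\begin{corollary}\label{cor:reduction}
Let $\cO$ be a complete discrete valuation ring of residue characteristic $p$, and let $X$ be a cubic fourfold over its fraction field $K$. Suppose that $H^4(X_{\overline K},\bQ_\ell)$ is unramified for some $\ell\neq p$. Then $\pi(X)$ extends to an $\cO$-point of $\cN$, and $X$ has good reduction if and only if this point avoids $\cD$. In particular, $X$ has good reduction if the residue field is finite and no eigenvalue of Frobenius on $H^4_\prim(X_{\overline K},\bQ_\ell(2))$ is a root of unity.
\end{corollary}

Now let $q$ be a power of $p$, and let $X$ be a cubic fourfold over $\bF_q$. We write $P_X\in\bQ[T]$ for the characteristic polynomial of the geometric Frobenius on $H^4_\prim(X_{\overline{\bF}_q},\bQ_\ell(2))$. It has degree $22$ and determines the zeta function of $X$. We call $X$ \emph{ordinary} if one root of $P_X$ has the $p$-adic valuation of $q$, one has that of $q^{-1}$, and the others are units.

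Deligne \cite{Del69} described ordinary abelian varieties over $\bF_q$ by lattices with an endomorphism. Building on Nygaard's canonical lifts \cite{Nyg83}, Taelman \cite{Tae20} did the same for ordinary K3 surfaces, assuming potential semi-stable reduction. Theorem \ref{th:image} gives an unconditional analogue for cubic fourfolds. It is stated in terms of \emph{root-free Frobenius lattices} $(\Lambda,h,f)$, where $f$ is an isometry of $\Lambda\otimes\bZ[1/p]$ no positive power of which fixes a root; see Definition \ref{def:frob}.

\begin{theorem}\label{th:equivalence}
For every prime power $q$, the groupoid of ordinary cubic fourfolds over $\bF_q$ is equivalent to the groupoid of root-free Frobenius lattices for $q$. If $X$ corresponds to $(\Lambda,h,f)$, then $P_X$ is the characteristic polynomial of $f$ on $h^\perp$.
\end{theorem}

Following the census of cubic fourfolds over $\bF_2$ in \cite{AKPW}, Auel and Petok \cite{AP25} posed a Honda--Tate problem for K3 categories and gave necessary conditions on the polynomials that come from cubic fourfolds. We solve the problem for ordinary cubic fourfolds without primitive Tate classes over $\overline{\bF}_q$. No extension of $\bF_q$ is needed.

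\begin{theorem}\label{th:honda}
Let $P\in\bQ[T]$ be monic of degree $22$ and without cyclotomic factors. There exists an ordinary cubic fourfold $X$ over $\bF_q$ with $P_X=P$ if and only if
\begin{enumerate}
\item all complex roots of $P$ have absolute value $1$;
\item $qP\in\bZ[T]$, and the coefficient of $T^{21}$ in $qP$ is prime to $p$;
\item $qP(-1)$ is a square, and $qP(1)$ is three times a square.
\end{enumerate}
\end{theorem}

\begin{remark}
Necessary conditions of type (3) go back to Elsenhans and Jahnel \cite{EJ15}. When $P$ has cyclotomic factors, Theorem \ref{th:equivalence} turns the question into one about definite lattices without roots, and we do not give a closed criterion. For K3 surfaces, Brandhorst and Takada \cite{BT26} treat the corresponding lattice problem by an algorithm.
\end{remark}

We construct $\cN$ and recall the period map in characteristic zero in \S\ref{sec:space}. Theorem \ref{th:image} and Corollary \ref{cor:reduction} are proved in \S\ref{sec:image}. In \S\ref{sec:frob}, we study canonical lifts and prove Theorem \ref{th:equivalence}. The proof of Theorem \ref{th:honda} occupies \S\ref{sec:poly}.

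\section{The period space}\label{sec:space}
Throughout, $k=\overline{\bF}_p$ and $W=W(k)$. The \emph{norm} of a vector $x$ is $(x,x)$, and $U$ denotes the hyperbolic plane.

\subsection{Lattices}
A \emph{cubic lattice} is a pair $(\Lambda,h)$, where $\Lambda$ is a unimodular lattice of signature $(21,2)$ and $h$ is a vector of norm $3$ such that $L=h^\perp$ is even. Then $L\cong U^2\oplus E_8^2\oplus A_2$. The middle cohomology of a complex cubic fourfold is a cubic lattice \cite{Has00}.

Let $R$ be the root lattice $E_6$. Fix a reflection $r$ in its Weyl group and a vector $e\in R$ of norm $12$ with $e/3\in R^\vee$. Define a linear map
\begin{equation}\label{eq:a}
a\colon\Lambda\to(L\oplus R)\otimes\bQ,\qquad a|_L=\mathrm{id},\quad a(h)=e,
\end{equation}
and put $V=a(\Lambda)+R$. This is an even unimodular lattice of signature $(26,2)$, in which $L$ and $R$ are the orthogonal complements of each other. An isometry $g$ of $L$ extends to an isometry of $\Lambda$ fixing $h$ if and only if it acts trivially on $L^\vee/L$. As $r$ acts trivially on $R^\vee/R$, this holds if and only if $g\oplus1$, or equivalently $g\oplus r$, preserves $V$. The same is true over each $\bZ_\ell$.

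\begin{lemma}\label{lem:roots}
Let $N\subset V$ be a primitive positive definite sublattice containing $R$. Then $N\setminus R$ contains a vector of norm $2$ if and only if $N\otimes\bQ$ contains a root of $(\Lambda,h)$.
\end{lemma}
\begin{proof}
The vectors of $R^\vee\setminus R$ have norm at least $4/3$ and congruent to $4/3$ modulo $2$. Both nonzero classes of $R^\vee/R$ contain vectors of norm $4/3$. Write a vector of norm $2$ in $N\setminus R$ as $x+y$ with $x\in L^\vee$ and $y\in R^\vee$. Then $x\neq0$, so $(y,y)<2$. Hence $y=0$ or $(y,y)=4/3$, and $x$ is a root. Conversely, any root $x$ can be completed in this way to a vector $x+y\in V$ of norm $2$.
\end{proof}

\subsection{Special endomorphisms}
Let $G=\GSpin(V)$, with spinor similitude $\nu$. It acts by left multiplication on the Clifford algebra $H=C(V)$. Let $\tS$ be the integral canonical model over $\bZ_{(p)}$ of the Shimura stack of $G$ of level $G(\widehat\bZ)$, and let $A\to\tS$ be the Kuga--Satake abelian scheme. Removing the automorphism $-1$ from all points gives the integral canonical model $\cS$ for $\SO(V)$, and $\tS\to\cS$ is an \'etale $\bZ/2$-gerbe. We use the following facts, which hold for all $p$; see \cite{Kis10,KM16}, \cite[\S\S4--5]{MP16} and \cite[\S\S4.1--4.5]{AGHM}. The objects in (S2) and (S3) descend to $\cS$.

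\begin{itemize}
\item[(S1)] The stack $\cS$ is separated and smooth of relative dimension $26$, and $\tS$ is finite over a moduli stack of polarized abelian varieties. The tower of prime-to-$p$ level structures over $\cS$ has the extension property: a morphism to it from the generic fiber of a regular, formally smooth $\bZ_{(p)}$-scheme extends to that scheme.
\item[(S2)] The lattice $V$ gives subsheaves $\bV_\ell$, $\bV_\dR$ and $\bV_\cris$ of the endomorphisms of the $\ell$-adic, de Rham and crystalline homology of $A$. They are local direct summands, carry perfect forms, and correspond under the comparison isomorphisms. The bundle $\bV_\dR$ is stable under the Gauss--Manin connection. It has a filtration $\Fil^1\subset\Fil^0=(\Fil^1)^\perp$, where $\Fil^1$ is an isotropic line subbundle.
\item[(S3)] An endomorphism of $A$ is \emph{special} if its realizations lie in these subsheaves. Over a connected base, this can be tested at one geometric point and one invertible prime $\ell$. At a geometric point $s$, the special endomorphisms form a positive definite lattice $V(s)$, with $x\circ x=(x,x)/2$. Over $\bC$, this is the lattice of Hodge classes. Special endomorphisms of given norm form a finite unramified stack over $\cS$.
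\item[(S4)] Let $B\to\overline B$ be a square-zero extension of Artinian local $W$-algebras with residue field $k$. Lifts of $s\in\tS(\overline B)$ to $B$ correspond to isotropic lines in $\bV_\cris(B)$ lifting $\Fil^1$. A special endomorphism of $A_s$ or of $A_s[p^\infty]$ lifts if and only if it is orthogonal to this line. In particular, the locus where it deforms is cut out by one equation.
\end{itemize}

\begin{definition}
Let $\cZ\to\cS$ be the finite unramified stack of isometric embeddings of $R$ into the special endomorphisms. The reflection $r$ acts on $\cZ$ by precomposition, and we put $\cN=[\cZ/\langle r\rangle]$. Let $\cD'\to\cN$ be the finite unramified stack of special endomorphisms of norm $2$ that do not lie in $R$. We denote its image by $\cD$.
\end{definition}

Let $\Omega$ be the space of isotropic lines $\bC\omega\subset L\otimes\bC$ with $(\omega,\overline\omega)<0$. Let $\Gamma$ be the group of isometries of $L$ acting trivially on $L^\vee/L$. All embeddings of $R$ in $V$ are conjugate under $\SO(V)$, by \cite{Nik80} and because $L$ contains a vector of norm $2$. It follows that
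\[ \cZ_\bC=[(\Gamma\cap\SO(L))\backslash\Omega],\qquad \cN_\bC=[\Gamma\backslash\Omega]. \]
Both stacks are connected, since $-1$ on a summand $U$ exchanges the two components of $\Omega$. The generic fiber $\cZ_\bQ$ is the Shimura stack of $\SO(L)$ whose level is the discriminant kernel \cite[\S6]{MP16}. By Lemma \ref{lem:roots}, $\cD_\bC$ is the locus where a root is a Hodge class.

The next proposition is essentially contained in \cite[\S\S6--8]{MP16} for odd $p$. We give a proof for all $p$.

\begin{proposition}\label{prop:N}
The stack $\cN$ is normal and flat of relative dimension $20$ over $\bZ_{(p)}$, and its special fiber is irreducible.
\end{proposition}
\begin{proof}
It suffices to treat $\cZ$. By (S4), it is \'etale locally cut out in $\cS$ by six equations. Their differentials on the special fiber are independent at $s\in\cZ(k)$ if the map $R\otimes k\to\Fil^0/\Fil^1$ is injective. The kernel of this map lies in the radical of $R\otimes k$. Thus $\cZ$ is smooth if $p\neq3$.

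Let $p=3$. The radical is spanned by $e$, so we consider the closed locus $Y\subset\cZ_k$ where $e_\dR\in\Fil^1$. The section $e_\dR$ vanishes nowhere. Otherwise $e$ would kill $A_s[3]$, and $e/3$ would be an endomorphism with square $2/3$. Hence $\Fil^1$ is spanned by a horizontal section along the reduced locus $Y$. By (S4), the unramified map $Y\to\cS_k$ has zero differential, so $Y$ is finite.

In all cases, $\cZ_k$ is a local complete intersection of dimension $20$ that is smooth outside finitely many points. Therefore $\cZ_k$ is normal, and $\cZ$ is flat and normal. By (S1), $\cZ\times_\cS\tS$ is then the normalization of a Siegel moduli stack in a Shimura stack of Hodge type. If such a model has geometrically reduced special fiber, its generic and special fibers have the same geometric connected components \cite[Corollary 4.1.11]{MP19}. So $\cZ_k$ is connected and normal, hence irreducible.
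\end{proof}

\subsection{The period map in characteristic zero}
The stack $\cM$ is the quotient by $\mathrm{PGL}_6$ of the complement of the discriminant hypersurface in $\bP^{55}$. It is a separated Deligne--Mumford stack \cite{Ben13}, smooth of relative dimension $20$, with geometrically irreducible fibers. Since the complement of a hypersurface is affine, the coarse moduli space of $\cM$ is an affine scheme \cite{Ses77}.

\begin{theorem}[\cite{Voi86,Laz10,Loo09,MP15}]\label{th:char0}
The period map is an isomorphism of stacks $\cM_\bQ\to\cN_\bQ\setminus\cD_\bQ$. For every prime $\ell$, it identifies the local system $H^4_\prim(\bZ_\ell(2))$ with $R^\perp\subset\bV_\ell$, compatibly with the gluing \eqref{eq:a}.
\end{theorem}

Over $\bC$, this combines the description of the image with the Torelli theorem in its strong form: every Hodge isometry preserving $h$ comes from a unique isomorphism of cubic fourfolds \cite[Chapter 6]{Huy23}. Descent to $\bQ$ is proved in \cite[\S5.13]{MP15} for the map to $\cZ$ from the double cover of $\cM$ that orients the primitive cohomology; see also \cite{Ito25}. That map intertwines the covering involution with $r$. Indeed, it does so over $\bC$, and the intertwining isomorphism is unique because the generic point has no automorphisms. Passing to quotients gives the statement above.

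\section{The image of the period map}\label{sec:image}
In this section, we extend the period map, show that it is an open immersion, and find its image.

\begin{lemma}\label{lem:extend}
The period map extends to a morphism $\pi\colon\cM\to\cN$. For $\ell\neq p$, the identification of local systems in Theorem \ref{th:char0} extends to $\cM$.
\end{lemma}
\begin{proof}
The pullback of $\bV_\ell$ to $\cM_\bQ$ is obtained by gluing the primitive cohomology to $R\otimes\bZ_\ell$. The monodromy acts on the latter by $1$ or $r$, according to its determinant on the former. For $\ell\neq p$, this local system extends to $\cM$ by smooth and proper base change. Hence the pullback of the prime-to-$p$ tower extends to a pro-\'etale cover of $\cM$. The extension property in (S1) and descent give a morphism $\cM\to\cS$. It lifts to $\cN$, because $\cM$ is normal and $\cN\to\cS$ is finite. The last assertion also follows from the normality of $\cM$.
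\end{proof}

\subsection{Local Torelli theorem}
In any characteristic, the Hodge numbers of a cubic fourfold are the same as over $\bC$. In a family, the Hodge and de Rham cohomology sheaves are locally free and the Hodge spectral sequence degenerates \cite{Del73}. In particular, $\Fil^3H^4_\dR=H^1(\Omega^3)$ has rank one.

\begin{lemma}\label{lem:KS}
Let $X$ be a cubic fourfold over $k$. Contraction with a generator of $H^1(X,\Omega^3_X)$ is an injection $H^1(X,T_X)\to H^2(X,\Omega^2_X)$.
\end{lemma}
\begin{proof}
We have $\Omega^4_X\cong\cO_X(-3)$, so $T_X\cong\Omega^3_X(3)$. The conormal sequence has a class $\xi\in H^1(T_X(-3))\cong H^1(\Omega_X^3)$, and it gives an exact sequence
\[ 0\to\Omega^2_X\to\Omega^3_{\bP^5}(3)|_X\to\Omega^3_X(3)\to0. \]
Up to sign, the connecting map $H^1(T_X)\to H^2(\Omega^2_X)$ is contraction with $\xi\in H^1(\Omega^3_X)$. It is injective if $H^1(\Omega^3_{\bP^5}(3)|_X)=0$. This follows from the vanishing of $H^1(\Omega^3_{\bP^5}(3))$ and $H^2(\Omega^3_{\bP^5})$, which holds in every characteristic.
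\end{proof}

For odd $p$, the next proposition is due to Madapusi Pera. To include $p=2$, we use integral $p$-adic Hodge theory in the way that Ito, Ito and Koshikawa \cite{IIK21} do for K3 surfaces.

\begin{proposition}\label{prop:etale}
The morphism $\pi$ is \'etale.
\end{proposition}
\begin{proof}
By Theorem \ref{th:char0}, we only need to consider a point $x\in\cM(k)$. Choose an affine \'etale neighborhood of $x$ in $\cM_W$, with connected special fiber, on which $\pi$ lifts to $\cZ\times_\cS\tS$. Let $\mathrm{Spf}\,B$ be its $p$-adic completion. Let $\cH$ be the fourth de Rham cohomology of the universal cubic over $B$. We write $\bV_p$ and $\bV_\dR$ also for their pullbacks.

On the generic fiber, \eqref{eq:a} defines a morphism of local systems
\[ a_p\colon H^4(\bZ_p(2))\to\bV_p\subset\End(T_pA). \]
We apply the relative de Rham comparison theorem \cite[Theorem 1.10]{Sch13} and the tensor functor $D_\dR$, which commutes with restriction to points \cite[Theorem 3.9]{LZ17}. This gives a horizontal map $a_\dR\colon\cH[1/p]\to\bV_\dR[1/p]$ sending $\Fil^{i+2}$ into $\Fil^i$. Let $b$ be its adjoint. The map $b$ is horizontal and sends $\Fil^1$ into $\Fil^3$. By \eqref{eq:a}, $b\circ a_\dR$ is the identity on the primitive part, which contains $\Fil^3$.

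We claim that $a_\dR(\cH)\subset\bV_\dR$. An element of $B[1/p]$ lies in $B$ if its value at every $W$-point is integral, so it suffices to check the claim at $W$-points. Let $Y$ be smooth and proper over $W$, with torsion-free crystalline cohomology. By \cite[Theorem 14.6]{BMS18}, the lattice $H^4_\dR(Y/W)=H^4_\cris(Y_k/W)$ is obtained from the Galois lattice $H^4_{\textup{\'et}}(Y_{\overline{W[1/p]}},\bZ_p)$ by a functor. See \cite[\S11]{IIK21} for the compatibility of the comparison maps involved. Thus an equivariant map between two such Galois lattices preserves the de Rham lattices. This applies to $a_p$, because $\End(T_pA)$ is a K\"unneth summand of $H^4(A\times A^\vee\times\bP^1,\bZ_p(2))$. Since $\bV_\dR$ is saturated in the endomorphisms of the de Rham homology of $A$, the claim follows. The forms on $\cH$ and $\bV_\dR$ are perfect, so $b$ is integral too.

Let $v$ be a tangent vector to $\cM_k$ at $x$ whose image in $\cS_k$ is zero. Let $\sigma$ be a local generator of $\Fil^3\cH$. The filtered bundle with connection $\bV_\dR$ is pulled back from $\cS$, so $\nabla_v(a_\dR\sigma)$ lies in the fiber of $\Fil^1$ at $x$. Hence
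\[ \nabla_v\sigma=b\bigl(\nabla_v(a_\dR\sigma)\bigr)\in\Fil^3\cH(x). \]
Modulo $\Fil^3$, the left-hand side is the contraction of $\sigma$ with the Kodaira--Spencer class of $v$ \cite[\S1.4]{Kat72}. The tangent space of $\cM_k$ embeds in $H^1(X,T_X)$, so Lemma \ref{lem:KS} gives $v=0$.

It follows that the map of complete local $W$-algebras $\widehat\cO_{\cN,\pi(x)}\to\widehat\cO_{\cM,x}$ is surjective. Both rings have dimension $21$, and the first is a domain by Proposition \ref{prop:N}. So the map is an isomorphism.
\end{proof}

\begin{corollary}\label{cor:open}
The morphism $\pi$ is an open immersion.
\end{corollary}
\begin{proof}
The diagonal $\cM\to\cM\times_\cN\cM$ is \'etale, and it is finite because $\cM$ and $\cN$ are separated. It has degree one over the generic fiber, which is dense since the target is flat over $\bZ_{(p)}$. So the diagonal is an isomorphism, and $\pi$ is an \'etale monomorphism.
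\end{proof}

\subsection{Proofs}
We first show that roots do not appear on the special fiber.

\begin{lemma}\label{lem:avoid}
The image of $\pi$ is disjoint from $\cD$.
\end{lemma}
\begin{proof}
Suppose that $\cD'\times_\cN\cM$ is nonempty. It is finite over $\cM$ and \'etale locally cut out by one equation, so its components have dimension at least $20$. Its generic fiber is empty by Theorem \ref{th:char0}. Hence it surjects onto $\cM_{\bF_p}$.

There is then a special endomorphism of norm $2$ outside $R$ over a finite extension of the function field of $\cM_k$. It does not lie in $R\otimes\bQ$, so its projection to $R^\perp$ is a nonzero primitive $\ell$-adic class. This class is fixed by an open subgroup of the geometric monodromy group. That is impossible, because the monodromy of the universal cubic fourfold is Zariski dense in the orthogonal group in every characteristic \cite[Theorem 11.4.9]{KS99}.
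\end{proof}

\begin{proof}[Proof of Theorem \ref{th:image}]
By Corollary \ref{cor:open}, we may regard $\cM$ as an open substack of $\cN$. Let $C$ be its complement. Lemma \ref{lem:avoid} says that $\cD\subset C$.

The coarse space of $\cM$ is affine, and it is open in the coarse space of $\cN$, which is separated. Hence $\pi$ is an affine morphism. It follows that $C$ has pure codimension one. Indeed, let $z$ be a generic point of $C$ in an \'etale chart of $\cN$. The punctured spectrum of $\cO_z$ is affine. If $z$ had codimension at least two, its ring of functions would be $\cO_z$ by normality, which is absurd.

By Proposition \ref{prop:N}, the only irreducible divisor of $\cN$ supported in characteristic $p$ is $\cN_{\bF_p}$. It is not contained in $C$, because $\cM_{\bF_p}$ is nonempty. Thus $C$ is the closure of $C_\bQ$. We have $C_\bQ=\cD_\bQ$ by Theorem \ref{th:char0}, and $\cD$ is closed. Therefore $C=\cD$.
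\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reduction}]
Inertia acts trivially on $\bV_\ell$ at the point $\pi(X)$. After a finite extension of $K$, this point lifts to $\tS$, and inertia acts on $T_\ell A$ by scalars. After a further extension, the action is also unipotent, hence trivial. Then $A$ has good reduction, and by (S1) the point $\pi(X)$ extends over a finite extension of $\cO$.

For large $n$, the cover of $\cN$ given by level $\ell^n$ structures on $\bV_\ell$ is a separated scheme. The point $\pi(X)$ lifts to it over an unramified extension $\cO'$ of $\cO$. A point of a separated scheme that extends over a finite extension of $\cO'$ already extends over $\cO'$. By \'etale descent, $\pi(X)$ extends over $\cO$. The criterion now follows from Theorem \ref{th:image}. Finally, if the residue field is finite and the special point lies in $\cD$, a power of Frobenius fixes a nonzero primitive class.
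\end{proof}

\section{Frobenius lattices}\label{sec:frob}
We fix a power $q$ of $p$ and a field embedding $\iota\colon\bC_p\to\bC$. Put $W_q=W(\bF_q)$ and $K_q=W_q[1/p]$. The following definition adapts the conditions of \cite{Tae20} to cubic fourfolds; the name is taken from \cite{BT26}.

\begin{definition}\label{def:frob}
A \emph{Frobenius lattice} for $q$ is a triple $(\Lambda,h,f)$, where $(\Lambda,h)$ is a cubic lattice and the following conditions hold.
\begin{itemize}
\item[(F1)] $f$ is an isometry of $\Lambda\otimes\bZ[1/p]$ fixing $h$.
\item[(F2)] $\Lambda\otimes\bZ_p=\Lambda^{-1}\oplus\Lambda^0\oplus\Lambda^1$, with summands of ranks $1$, $21$, $1$ such that $f\Lambda^i=q^i\Lambda^i$.
\item[(F3)] The lines $\Lambda^{1}\otimes_\iota\bC$ and $\Lambda^{-1}\otimes_\iota\bC$ are complex conjugate, and the real plane underlying their sum is negative definite.
\end{itemize}
It is \emph{root-free} if no root is fixed by a positive power of $f$. A morphism is an isometry compatible with $h$ and $f$.
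\end{definition}

Comparing valuations of eigenvalues, we see that $\Lambda^{\pm1}$ are isotropic and orthogonal to $\Lambda^0$. So they span a hyperbolic plane in $L\otimes\bZ_p$. We give $\Lambda$ the Hodge structure with $\Lambda^{2+i,2-i}=\Lambda^i\otimes_\iota\bC$.

\begin{lemma}\label{lem:hodge}
A vector of $\Lambda\otimes\bQ$ is a Hodge class if and only if it is fixed by a positive power of $f$.
\end{lemma}
\begin{proof}
The integral Hodge classes form the lattice $\Lambda\cap\Lambda^0$. It is preserved by $f$ by (F1) and (F2), and it is positive definite by (F3). So $f$ has finite order on it. The converse holds because the eigenvalues of $f$ on $\Lambda^{\pm1}$ are not $p$-adic units.
\end{proof}

\subsection{Canonical lifts}
Canonical lifts on orthogonal Shimura varieties are well known for odd $p$. The following argument also applies to $p=2$. We write $\chi$ for the cyclotomic character.

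\begin{proposition}\label{prop:can}
Let $s\in\tS(k)$ be a point such that $A_s$ is ordinary. There is a unique lift $s_\can\in\tS(W)$ whose abelian scheme is the Serre--Tate canonical lift of $A_s$. Identify its $p$-adic Tate module with $H_p=H\otimes\bZ_p$, compatibly with the $G$-structure. Let $\mu(z)$ act by $z$ on the multiplicative part of $H_p$ and trivially on the \'etale part. Then $\mu$ is a cocharacter of $G_{\bZ_p}$, and its weight spaces on $V\otimes\bZ_p$ have ranks $1$, $26$, $1$.
\end{proposition}
\begin{proof}
The slope decomposition of the Dieudonn\'e module of $A_s$ splits $\bV_{\cris,s}$ into parts of slopes $-1$, $0$, $1$ and ranks $1$, $26$, $1$. The middle part is $N\otimes W$, where $N$ is the $\bZ_p$-lattice of special endomorphisms of $A_s[p^\infty]$. Thus $N$ is unimodular of rank $26$.

Suppose that we have lifted $s$ and $N$ to $W/p^n$. The complement of $N$ in $\bV_\cris(W/p^{n+1})$ is a unimodular quadratic module of rank two, and its reduction contains $\Fil^1$. The scheme of isotropic lines in such a module is \'etale. So by (S4), there is a unique lift to $W/p^{n+1}$ to which $N$ lifts. In the limit we obtain $s_\can$. All endomorphisms of $A_s[p^\infty]$ lift to the Serre--Tate lift, so this also proves uniqueness.

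The Galois group of $W[1/p]$ acts on $H_p$ through $G(\bZ_p)$, and it fixes $N\subset V\otimes\bZ_p$ pointwise. Hence it acts through the units of the even Clifford algebra $C^+(N^\perp)$, which is a quadratic \'etale $\bZ_p$-algebra. Since $A_s$ is ordinary, the Jordan--H\"older factors of $H_p\otimes\bQ_p$ are $1$ and $\chi$. If $C^+(N^\perp)$ were a domain, its two eigencharacters would be conjugate, and they could not be $1$ and $\chi$. Therefore $C^+(N^\perp)=\bZ_p\times\bZ_p$, and its idempotents split $H_p$ into a summand with trivial action and a summand with action $\chi$. By Tate's theorem, the $p$-divisible group of the lift is the product of an \'etale and a multiplicative group. So the lift is canonical. The cocharacter $\mu$ is one factor of the torus $C^+(N^\perp)^\times\subset G_{\bZ_p}$, and $N^\perp$ is a hyperbolic plane. This gives the last assertion.
\end{proof}

Let $X$ be an ordinary cubic fourfold over $\bF_q$. Its image in $\cS(\bF_q)$ lifts to a point $s\in\tS(\bF_q)$, since $H^2(\bF_q,\bZ/2)=0$. If $\lambda_1^{\pm1},\dots,\lambda_{14}^{\pm1}$ are the eigenvalues of Frobenius on $\bV_\ell$, then those on $T_\ell A_s$ are $q^{1/2}\prod_i\lambda_i^{\pm1/2}$. Hence $A_s$ is ordinary.

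By uniqueness, $s_\can$ is defined over $W_q$, and its image in $\cS$ does not depend on the choice of $s$. All special endomorphisms lift to $s_\can$, so we obtain a $W_q$-point of $\cN\setminus\cD$. By Theorem \ref{th:image}, this is a cubic fourfold $X_\can$ over $W_q$. It lifts $X$ and is functorial for isomorphisms. Put $\Lambda=H^4(X_\can\otimes_\iota\bC,\bZ(2))$.

\begin{proposition}\label{prop:functor}
There is a unique isometry $f$ of $\Lambda\otimes\bQ$ that induces the geometric Frobenius of $X$ on $\Lambda\otimes\bQ_\ell$ for all $\ell\neq p$. The triple $(\Lambda,h,f)$ is a root-free Frobenius lattice, and its Hodge structure is that of $X_\can\otimes_\iota\bC$.
\end{proposition}
\begin{proof}
Uniqueness is clear. Identify $V$ with the lattice glued from $\Lambda$ and $R$, and $H$ with the first homology of $A_{s_\can}\otimes_\iota\bC$. The Frobenius endomorphism of $A_s$ lifts, and so defines $\varphi\in\End(H)$. On $H\otimes\bQ_\ell$, it agrees with the arithmetic Frobenius, which lies in $G(\bQ_\ell)$. Hence $\varphi\in G(\bQ)$.

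The isometry $f_V\colon x\mapsto\varphi^{-1}x\varphi$ of $V\otimes\bQ$ is the geometric Frobenius on each $\bV_\ell$. It acts on $R$ by $1$ or $r$. Let $f$ be its restriction to $L\otimes\bQ$, extended by $f(h)=h$. Then $f$ induces the Frobenius of $X$, and (F1) holds.

On the \'etale part of $H_p$, the map $\varphi$ is an automorphism. On the multiplicative part, it is $q$ times an automorphism. Thus $\varphi=u\mu(q)$, where $u\in G(\bZ_p)$ commutes with $\mu$. Let $V^i\subset V\otimes\bZ_p$ be the summand on which conjugation by $\mu(z)$ is $z^{-i}$. Then $f_VV^i=q^iV^i$ and $R\subset V^0$. Since $f_V$ acts trivially on $R^\vee/R$, undoing the gluing gives (F2), with $\Lambda^{\pm1}=V^{\pm1}$.

The eigenvalues of $\varphi$ on the Lie algebra of $A_{s_\can}$ are non-units. So the Hodge decomposition of $H\otimes\bC$ is the weight decomposition of $\mu\otimes_\iota\bC$; compare \cite[\S8]{Del69}. It follows that $\Lambda^1\otimes_\iota\bC=H^{3,1}$ and $\Lambda^{-1}\otimes_\iota\bC=H^{1,3}$, which gives (F3). The triple is root-free by Lemma \ref{lem:hodge} and Theorem \ref{th:char0}.
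\end{proof}

\subsection{The equivalence}
We recall Deligne's theorem \cite{Del69}. Let $H$ be a free $\bZ$-module of finite rank with a semisimple endomorphism $\varphi$. Suppose that the eigenvalues of $\varphi$ have absolute value $\sqrt q$, that half of them are $p$-adic units, and that $q\varphi^{-1}$ preserves $H$. Then there is an ordinary abelian variety $B$ over $\bF_q$ such that $(H,\varphi)$ is the homology of $B_\can\otimes_\iota\bC$ with its lifted Frobenius.

\begin{proof}[Proof of Theorem \ref{th:equivalence}]
Proposition \ref{prop:functor} defines a functor $X\mapsto(\Lambda,h,f)$, and it gives the assertion about $P_X$.

The functor is faithful by the uniqueness in the Torelli theorem. Let $t$ be an isomorphism between the triples of $X$ and $X'$. It is a Hodge isometry, so it comes from a unique isomorphism $g$ between the complex fibers of $X_\can$ and $X'_\can$. The scheme of isomorphisms between $X_\can$ and $X'_\can$ is finite over $W_q$. In particular, $g$ is defined over $\overline K_q$. The Galois group acts on $\ell$-adic cohomology through powers of $f$ and $f'$. Hence every conjugate of $g$ also induces $t$, and so equals $g$. Thus $g$ is defined over $K_q$ and extends over $W_q$. Its reduction maps to $t$, so the functor is full.

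It remains to prove essential surjectivity. Let $(\Lambda,h,f)$ be a root-free Frobenius lattice. Form $V$, and let $f_V$ be whichever of $f|_L\oplus1$ and $f|_L\oplus r$ has determinant one. The Hodge structure of $\Lambda$ defines a point $y\in\tS(\bC)$, whose abelian variety $A_y$ has homology $H=C(V)$. By (F2), we have $V\otimes\bZ_p=\Lambda^{-1}\oplus V^0\oplus\Lambda^1$ with $f_VV^0=V^0$. The even Clifford algebra of $\Lambda^{-1}\oplus\Lambda^1$ gives a cocharacter $\mu$ of $G_{\bZ_p}$ with weights $0$ and $1$ on $H_p$. We normalize it so that conjugation by $\mu(z)$ is $z^{-i}$ on $\Lambda^i$ for $i=\pm1$. Then $\nu(\mu(z))=z$, and $\mu\otimes_\iota\bC$ gives the Hodge decomposition of $H\otimes\bC$.

The map $G\to\SO(V)$ has kernel $\mathbb{G}_m$, so it is surjective on $\bQ$-points and on $\bZ_\ell$-points. Lift $f_V^{-1}$ to $\varphi\in G(\bQ)$. After multiplying $\varphi$ by a rational number, we may assume that
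\[ \varphi\in G(\bZ_\ell)\ \text{ for all }\ell\neq p,\qquad u:=\varphi\mu(q)^{-1}\in G(\bZ_p). \]
In particular, $\nu(\varphi)=\pm q$. Since $\varphi$ commutes with $\mu$, it is an endomorphism of $A_y$. It multiplies the polarization by $\nu(\varphi)$. Positivity of the Rosati involution shows that $\nu(\varphi)=q$, and that $\varphi$ is semisimple with eigenvalues of absolute value $\sqrt q$. The other hypotheses of Deligne's theorem follow from $\varphi=u\mu(q)$. Let $B$ be the resulting abelian variety over $\bF_q$. Then $B_\can\otimes_\iota\bC=A_y$, because the two have the same Hodge structure on $H$.

An element $\sigma$ of the Galois group of $K_q$ acts on the Tate module $H\otimes\widehat\bZ$ of $B_\can$ by
\[ \rho(\sigma)=\varphi^{\deg\sigma}\ \text{ at }\ell\neq p,\qquad \rho(\sigma)=u^{\deg\sigma}\mu(\chi(\sigma))\ \text{ at }p. \]
Here $\deg\sigma\in\widehat\bZ$ is the image of $\sigma$ in the Galois group of $\bF_q$. So $\rho$ takes values in $G(\widehat\bZ)$, and $\nu\circ\rho=\chi$. The latter shows that the polarization is defined over $K_q$.

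At infinite level, the Shimura variety of $G$ embeds over $\bQ$ in a Siegel variety \cite[Proposition 1.15]{Del71}. Consider the point above $y$ given by the tautological level structure. An automorphism $\sigma$ of $\bC$ over $K_q$ sends it to its translate by $\rho(\sigma)$, since this holds on the Siegel variety. Thus $y$ descends to a $K_q$-point of $\tS$ with abelian variety $B_\can\otimes K_q$. By (S1), it extends to a $W_q$-point.

The lattice $R$ consists of Hodge classes, and Galois acts on it through $\langle r\rangle$. So we obtain a $W_q$-point of $\cN$. Every special endomorphism of its geometric special fiber lifts to the canonical lift, and is therefore a Hodge class in $V$. By Lemmas \ref{lem:roots} and \ref{lem:hodge} and the root-free assumption, this point avoids $\cD$. By Theorem \ref{th:image}, it is a cubic fourfold over $W_q$. Its special fiber $X$ has Frobenius $f$ and is ordinary by (F2). The lift is $X_\can$ by Proposition \ref{prop:can}, so the triple of $X$ is $(\Lambda,h,f)$.
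\end{proof}

\section{Characteristic polynomials}\label{sec:poly}
In this section, we prove Theorem \ref{th:honda}. We follow the local-global method of Bayer-Fluckiger and Taelman \cite{BFT20} for even unimodular lattices, with changes at the primes $3$ and $p$.

Let $F$ be $\bQ$ or a completion of $\bQ$. Let $Q\in F[T]$ be monic, separable and reciprocal, with $Q(1)Q(-1)\neq0$. Put $E=F[T]/(Q)$, and let $\alpha$ be the class of $T$. The involution $\overline\alpha=\alpha^{-1}$ has a fixed algebra $E_0$, and we write $E=E_0(\sqrt d)$. For $c\in E_0^\times$, multiplication by $\alpha$ is an isometry of the form
\[ b_c(x,y)=\Tr_{E/F}(cx\overline y). \]
Every quadratic space with an isometry of characteristic polynomial $Q$ arises in this way. The pair $(b_c,\alpha)$ depends only on $c$ modulo norms from $E$. We use three standard formulas \cite{BFT20}. Modulo squares,
\begin{equation}\label{eq:det}
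\det b_c=Q(1)Q(-1),\qquad \text{the spinor norm of $\alpha$ is }Q(-1).
\end{equation}
The Hasse--Witt invariant is given by
\begin{equation}\label{eq:hasse}
\epsilon(b_c)=\epsilon(b_1)+\mathrm{cor}_{E_0/F}(c,d)\quad\text{in }\mathrm{Br}(F).
\end{equation}

\subsection{The local problem}
We need the following criterion \cite[Theorem 8.1]{BFT20}. Let $\alpha$ be an isometry of determinant one of a quadratic space over $\bQ_2$. Suppose that the space contains an $\alpha$-stable unimodular lattice and an even unimodular lattice, and that the spinor norm of $\alpha$ has even valuation. Then the space contains an $\alpha$-stable even unimodular lattice.

\begin{proposition}\label{prop:local}
Let $\ell$ be a prime, and let $M$ be $L\otimes\bZ_\ell$ or the orthogonal complement of a hyperbolic plane in it. Let $Q\in\bZ_\ell[T]$ be monic, separable and reciprocal, of degree equal to the rank of $M$. Suppose that $Q(1)Q(-1)$ equals $\det M$ modulo $(\bQ_\ell^\times)^2$, and that $v_\ell(Q(-1))$ is even. Then $M$ has an isometry with characteristic polynomial $Q$ that acts trivially on $M^\vee/M$.
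\end{proposition}
\begin{proof}
Write $E_0=\prod_wE_{0,w}$ as a product of fields, and correspondingly $E=\prod_wE_w$. We choose $c=(c_w)$ and an $\alpha$-stable lattice factor by factor.

If $E_w/E_{0,w}$ is split or unramified, let $c_w$ generate the inverse different of $E_{0,w}$. The maximal order of $E_w$ is then an even unimodular lattice. Moreover, the norms of $\alpha\pm1$ from $E_w$ to $\bQ_\ell$ have even valuation.

If $E_w/E_{0,w}$ is ramified, let $\kappa_w$ be the residue field. The image of $\alpha$ in $\kappa_w$ is a sign $\varepsilon_w$. For any $c_w$, there is a fractional ideal of $E_w$ which is an integral lattice and whose discriminant group $D_w$ is $0$ or $\kappa_w$. The isometry $\alpha$ acts on $D_w$ by $\varepsilon_w$.

Suppose that $\ell$ is odd. For ramified $w$, the different of $E_w/\bQ_\ell$ has odd valuation, so $D_w=\kappa_w$. Multiplying $c_w$ by a unit that is not a square in $\kappa_w$ changes the square class of the determinant of the $\bF_\ell$-form $D_w$. The element $\beta=\alpha-\varepsilon_w$ satisfies $\overline\beta/\beta=-\varepsilon_w/\alpha\equiv-1$, so it has odd valuation in $E_w$. On the other hand, $\alpha+\varepsilon_w$ is a unit. Thus the total discriminant group is an orthogonal sum $D_+\oplus D_-$, where $\alpha$ acts on $D_\pm$ by $\pm1$ and
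\[ \dim_{\bF_\ell}D_\pm\equiv v_\ell(Q(\pm1))\pmod2. \]
The determinant of each nonzero $D_\pm$ can be chosen freely. By assumption, $\dim D_-$ is even, and $\dim D_+$ is odd exactly when $\ell=3$. We can therefore make $D_-$ hyperbolic, and make $D_+$ the sum of $M^\vee/M$ and a hyperbolic space. Maximal isotropic subspaces of $D_+$ and $D_-$ define an $\alpha$-stable overlattice. It has the discriminant form of $M$, with trivial action of $\alpha$. It also has the rank and determinant of $M$, so it is isometric to $M$.

Suppose that $\ell=2$. Even unimodular $\bZ_2$-lattices are classified by rank and determinant, so it suffices to find one that is $\alpha$-stable. We already have one if no $w$ is ramified. Otherwise, by \eqref{eq:hasse}, multiplying one ramified $c_w$ by a non-norm changes $\epsilon(b_c)$. So we may assume that $(E,b_c)\cong M\otimes\bQ_2$. The isometry $\alpha$ acts trivially on the $\bF_2$-space $\bigoplus_wD_w$, whose dimension is even because $\det M$ is a unit. A nondegenerate symmetric bilinear space of even dimension over $\bF_2$ has a Lagrangian subspace. This gives an $\alpha$-stable unimodular lattice. By \eqref{eq:det}, the criterion above applies and finishes the proof.
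\end{proof}

\subsection{The global problem}
The following observation is familiar for Weil polynomials of K3 type; compare \cite[\S\S3--4]{BT26}.

\begin{lemma}\label{lem:irr}
Let $P$ be as in Theorem \ref{th:honda}, and suppose that it satisfies \textup{(1)} and \textup{(2)}. Then $P$ is irreducible and reciprocal. Over $\bQ_p$, it factors as $(T-\lambda)(T-\lambda^{-1})P^0$, where $v_p(\lambda)=v_p(q)$ and the roots of $P^0\in\bZ_p[T]$ are units.
\end{lemma}
\begin{proof}
The roots of $P$ lie on the unit circle and differ from $\pm1$. So every rational factor of $P$ is reciprocal. Condition (2) determines the Newton polygon, which gives the factorization. The irreducible factor vanishing at $\lambda$ also vanishes at $\lambda^{-1}$. The roots of the complementary factor are algebraic integers all of whose conjugates have absolute value $1$. They are roots of unity by Kronecker's theorem, so that factor is constant.
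\end{proof}

\begin{proof}[Proof of Theorem \ref{th:honda}]
Suppose that $P=P_X$, and let $(\Lambda,h,f)$ be the triple of $X$. Condition (1) is part of the Weil conjectures, and (2) follows from (F1) and (F2). By Lemma \ref{lem:irr}, $P$ is irreducible and $\det f=1$. The isometry $f|_L\oplus1$ of $V\otimes\bQ$ is the image of $\varphi^{-1}\in G(\bQ)$, and $\nu(\varphi)=q$. So its spinor norm is $q$. Since $\det L=3$, formula \eqref{eq:det} gives (3).

Conversely, suppose that (1)--(3) hold. Let $E=\bQ[T]/(P)$, which is a CM field by Lemma \ref{lem:irr}. For each place $v$ of $\bQ$, we choose $c_v\in(E_0\otimes\bQ_v)^\times$ such that $(E\otimes\bQ_v,b_{c_v})\cong L\otimes\bQ_v$. At the finite places we also choose a lattice $L'_v$ isometric to $L\otimes\bZ_v$.

At infinity, let $c_\infty$ be negative at the real place of $E_0$ below the embedding $\alpha\mapsto\iota(\lambda)$, and positive at the other real places. This gives signature $(20,2)$.

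At $\ell\neq p$, apply Proposition \ref{prop:local} to $P$ and $L\otimes\bZ_\ell$. Its hypotheses follow from (3). For almost all $\ell$, we may take $c_\ell=1$ and $L'_\ell=\cO_E\otimes\bZ_\ell$.

At $p$, write $L\otimes\bZ_p=(U\otimes\bZ_p)\oplus M$, so that $\det M=-3$. We have
\[ P(1)P(-1)=-(\lambda-\lambda^{-1})^2P^0(1)P^0(-1),\qquad v_p(P^0(-1))=v_p(qP(-1)). \]
So Proposition \ref{prop:local} applies to $P^0$ and $M$. Extend the resulting isometry by $\lambda$ and $\lambda^{-1}$ on the two isotropic lines of $U\otimes\bQ_p$. This is an isometry of $L\otimes\bQ_p$ with characteristic polynomial $P$, and it defines $c_p$ and $L'_p$.

The local invariants of $\epsilon(L\otimes\bQ)$ have sum zero, and so do those of $\epsilon(b_1)$. By \eqref{eq:hasse}, the local invariants of the symbols $(c_v,d)$, taken over all places of $E_0$, have sum zero as well. By class field theory, there exists $c\in E_0^\times$ such that $c_v/c$ is a norm from $E\otimes\bQ_v$ for every $v$. For almost all $v$, it is the norm of a unit. Transporting the lattices $L'_\ell$ to $(E,b_c)$, we obtain a lattice $L'\subset E$ in the genus of $L$. This genus has a single class \cite{Nik80}, so $L'\cong L$.

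Glue $L'$ and $\bZ h$ to a cubic lattice $\Lambda$. Let $f$ act by $\alpha$ on $L'\otimes\bQ$ and fix $h$. The local isometries act trivially on the discriminant groups, so (F1) and (F2) hold. Condition (F3) holds by the choice of $c_\infty$. As $P$ has no cyclotomic factor, $(\Lambda,h,f)$ is root-free. Theorem \ref{th:equivalence} now gives an ordinary cubic fourfold $X$ over $\bF_q$ with $P_X=P$.
\end{proof}

\end{document}
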